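\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ub}{\overline u}
\newcommand{\Ub}{\overline U}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\Dcal}{\mathcal D}
\newcommand{\Ical}{\mathcal I}
\DeclareMathOperator{\dive}{div}

\begin{document}

\title[Jin--Xin relaxation in several dimensions]
{Jin--Xin relaxation of convex conservation laws in several space dimensions}
\author{Claude}
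\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the zero relaxation limit of the Jin--Xin system for a scalar
conservation law in any number of space dimensions. For a flux which is convex
or concave in every direction, we prove that the strict subcharacteristic
condition implies convergence to the entropy solution. The result is global in
time and allows large, discontinuous data out of equilibrium. The convergence is
strong for strictly convex flux, and has an algebraic rate for uniformly convex
flux and data of bounded variation. In dimension two or more, the system has
neither a maximum principle nor an $L^1$ contraction property. The proof uses a
single local entropy inequality, from which we deduce an approximate minimum
principle for a primitive of the solution.
\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with the relaxation system
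\begin{equation}\label{JX}
\del_t u+\dive v=0,\qquad \del_t v+A\nabla u=\frac1\eps\big(f(u)-v\big),
\end{equation}
which Jin and Xin \cite{JX} proposed as a semilinear approximation of the scalar
conservation law
\begin{equation}\label{CL}
\del_t u+\dive f(u)=0,\qquad u:[0,\infty)\times\RR^d\to\RR,
\end{equation}
and on which their relaxation schemes are built. The matrix $A$ is constant,
symmetric and positive definite. Formally, \eqref{JX} adds to \eqref{CL} a
viscosity with matrix $\eps(A-f'\otimes f')$. The positivity of this matrix is
the subcharacteristic condition (see Liu \cite{Liu} and Chen, Levermore and Liu
\cite{CLL}), and the basic question is whether it guarantees convergence to
Kruzhkov's entropy solution as $\eps\to0$. Our aim is to answer this question
for convex flux, in every dimension and beyond the formation of shocks.

In one dimension the question was settled by Natalini \cite{N1}, who used the
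fact that \eqref{JX} can then be put in a diagonal, order-preserving form. In
several dimensions, Katsoulakis and Tzavaras \cite{KT} and Natalini \cite{N2}
proved convergence for other relaxation models, which are diagonal by
construction. For \eqref{JX} itself with $d\ge2$, the literature covers smooth
limits (Yong \cite{Yong}), the stability of planar profiles (Luo and Xin
\cite{LX}, Sroczinski and Zumbrun \cite{SZ}), and the diffusive scaling
(Crin-Barat and Shou \cite{CS}). To our knowledge, the sufficiency of the
subcharacteristic condition for general data has remained open when $d\ge2$,
even for Burgers' flux.

The obstacle is that the principal part of \eqref{JX} is the system of
acoustics. For $d\ge2$ it is ill-posed in every Lebesgue space other than $L^2$
(Brenner \cite{Br}), so that invariant regions, $L^1$ contraction and the
Kruzhkov inequalities are not available. One is left with an energy estimate,
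that is, with one entropy. Panov \cite{Pa} and De Lellis, Otto and
Westdickenberg \cite{DOW} showed that one entropy selects the correct solution
of a convex conservation law on the line. However, their theorem cannot simply
be applied on each line parallel to the flux. The energy estimate gives no
compactness across these lines. It allows variations on the transverse scale
$\sqrt\eps$, at which neighboring lines interact at order one.

We treat all fluxes of the form $f(u)=f(0)+h(u)b+uc$, with $h$ convex and
$b,c\in\RR^d$. Among smooth fluxes, these are exactly the ones without
inflection in any direction. No smallness, smoothness or preparation of the data
is required, and the constant in the subcharacteristic condition cannot be
improved. Fluxes with inflection points are not covered.

We begin with a local entropy inequality for square-integrable solutions. It
adapts to rough data the damped wave energy estimate used by Tzavaras \cite{Tz}
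and Gosse and Tzavaras \cite{GT}. Its dissipation replaces a bound on the total
variation, as in the analysis of finite volume schemes by Cockburn, Coquel and
LeFloch \cite{CCL}. From \cite{DOW} we take the idea of testing the entropy
inequality with a function of a primitive $W$ of the solution, together with the
algebraic inequality \eqref{sign} below. The new ingredient is the weight
$(W-s)^{-\alpha}$, in which $s$ is determined on each line by a minimization
problem. This weight is singular enough to detect the minimum of $W$ for every
$\alpha>0$, and for small $\alpha$ the interaction between lines is absorbed by
the entropy dissipation.

For the relaxation of one-dimensional systems, see Serre \cite{Se} and Bianchini
\cite{Bi}. For more on solutions with one entropy, see Krupa and Vasseur
\cite{KV} and Cao and Chen \cite{CC}.

Section~\ref{PR} collects the known facts that we need, and Section~\ref{MR}
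contains the assumptions and the main theorem. The entropy estimates and the
minimum principle are established in Section~\ref{EE} and applied in
Section~\ref{PC}. Section~\ref{EX} gives an example and discusses the
assumptions.

\section{Preliminaries}\label{PR}

\subsection{The relaxation system}

Let $f$ be globally Lipschitz continuous. The left-hand side of \eqref{JX} is
symmetrizable hyperbolic with constant coefficients. Hence, by Duhamel's formula
and Picard iteration, any data $(u_0,v_0)\in L^2_{\rm loc}(\RR^d)$ give rise to
a unique solution $(u^\eps,v^\eps)\in C([0,\infty);L^2_{\rm loc})$. When $A$ is
the identity, the speed of propagation is $1$. Eliminating $v^\eps$ gives
\begin{equation}\label{wave}
\del_tu^\eps+\dive f(u^\eps)=\eps\big(\dive(A\nabla u^\eps)-\del_t^2u^\eps\big).
\end{equation}

\subsection{Entropy solutions}

The first part of the next statement is due to Kruzhkov \cite{Kr}. The second is
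the Hopf--Lax formula; see \cite{Lax}, and \cite{BE,KR} for general convex flux.

\begin{theorem}\label{known}
For $f\in C^1$ and $u_0\in L^\infty(\RR^d)$, the equation \eqref{CL} has a
unique bounded entropy solution $u^*\in C([0,\infty);L^1_{\rm loc})$ with data
$u_0$. It satisfies the maximum principle and propagates with speed at most
$\sup|f'|$. The $L^1$ distance between two such solutions is non-increasing in
time.

If $d=1$, $f=h$ is convex with $h(0)=0$, and $u_0$ has compact support, then
$U^*=\int_{-\infty}^xu^*$ is given by
\[
U^*(t,x)=\inf_{\xi\in\RR}\big(U^*(0,x-\xi t)+t\,h^*(\xi)\big),\qquad t>0,
\]
where $h^*$ is the Legendre transform of $h$.
\end{theorem}

\section{Assumptions and main result}\label{MR}

\subsection{Assumptions on the flux}

We impose two conditions on $f\in C^1(\RR;\RR^d)$.
\begin{itemize}
\item \emph{Subcharacteristic condition:} for some $\lambda\in(0,1)$,
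\begin{equation}\label{sub}
A^{-1}f'(u)\cdot f'(u)\le\lambda^2,\qquad u\in\RR.
\end{equation}
\item \emph{Convexity condition:} there are $b,c\in\RR^d$, $b\ne0$, and a convex
function $h$ such that
\begin{equation}\label{conv}
f(u)=f(0)+h(u)\,b+u\,c,\qquad u\in\RR.
\end{equation}
\end{itemize}

\begin{remark}
For $f\in C^2$, \eqref{conv} holds if and only if $\xi\cdot f$ is convex or
concave for each $\xi\in\RR^d$. Indeed, two non-zero values of $f''$ are either
positively proportional or have scalar products of opposite signs with some
$\xi$. Since there is no invariant region, \eqref{sub} is imposed on all of
$\RR$. The solution of \eqref{CL} does not change if $h$ is continued affinely
outside an interval containing the values of $u_0$.
\end{remark}

\subsection{The convergence theorem}

\begin{theorem}[\textbf{Zero relaxation limit}]\label{main}
Let $d\ge1$ and assume \eqref{sub} and \eqref{conv}. Let
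$u_0\in L^\infty(\RR^d)$ take its values in a compact interval $\Ical$, and let
$v_0\in L^2_{\rm loc}(\RR^d;\RR^d)$. Denote by $(u^\eps,v^\eps)$ the solution of
\eqref{JX}, and by $u^*$ the entropy solution of \eqref{CL}, with these data.
Then, as $\eps\to0$:
\begin{enumerate}
\item $u^\eps(t)\to u^*(t)$ weakly in $L^2_{\rm loc}(\RR^d)$ for every $t\ge0$,
and $v^\eps\to f(u^*)$ in the sense of distributions.
\item If $h$ is strictly convex in a neighborhood of $\Ical$, then
$u^\eps\to u^*$ strongly in $L^1_{\rm loc}([0,\infty)\times\RR^d)$.
\item If $h$ is uniformly convex in a neighborhood of $\Ical$, $h'$ is locally
Lipschitz continuous and $u_0\in BV_{\rm loc}$, then for every $T>0$ and every
ball $\Bcal$,
\[
\|u^\eps-u^*\|_{L^1((0,T)\times\Bcal)}\le C\eps^\gamma,
\]
where $C$ is independent of $\eps$, and $\gamma>0$ depends only on $d$ and
$\lambda$.
\end{enumerate}
\end{theorem}

\subsection{Normalization and notation}

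We subtract $f(0)$ from $f$ and $v$, apply $A^{-1/2}$ to the space variable, to
$v$ and to $f$, and rotate the axes. After multiplying $h$ by a positive
constant and adding a linear function to it, we may assume that
\[
A=\mathrm{Id},\qquad f(u)=h(u)e_1+uc,\qquad c\perp e_1,\qquad h(0)=0,\qquad
(h')^2+|c|^2\le\lambda^2.
\]
We write $z=(x,y)\in\RR\times\RR^{d-1}$, regard $c$ also as a vector of
$\RR^{d-1}$, and drop the superscript $\eps$.

Fix $T$ and $\Bcal$. By finite speed of propagation, setting the data equal to
zero outside a larger ball changes nothing in $[0,T]\times\Bcal$. We may thus
assume that $u,v,u^*$ are supported in $\{|z|\le R-3\}$ for $t\le T$, with some
$R>3$. We extend them periodically to $\TT^d=(\RR/2R\mathbb Z)^d$ and put
$\Omega=(-R,R)\times\TT^{d-1}$. Integrals in $y$ are taken over $\TT^{d-1}$,
which is a point if $d=1$. Finally, we set
\begin{gather*}
L=\eps\del_t^2+\del_t-\eps\Delta,\qquad D=\del_t+c\cdot\nabla_y,\qquad
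B=\mathrm{Id}-c\otimes c\ge(1-\lambda^2)\,\mathrm{Id},\\
\sigma=(1-\lambda)\eps,\qquad \ell=\eps^{11/12},
\end{gather*}
and take $\eps$ so small that $\sqrt d\,\eps\le\ell\le1$.

In Lemmas \ref{local}, \ref{scale} and \ref{rel}, the constants $C$ depend only
on $d$ and $\lambda$. Elsewhere they may also depend on $T$, $R$, $h$ and the
data.

\section{Entropy estimates}\label{EE}

\subsection{Local entropy inequality and dissipation bound}

Since $u$ is only square-integrable, we apply the energy method to
\[
w=(1-\sigma^2\Delta)^{-1}u\in C([0,T];H^2)\cap C^1([0,T];H^1)\cap C^2([0,T];L^2).
\]
By \eqref{wave}, the function $\theta=Lw$ solves
\begin{equation}\label{theta}
\theta-\sigma^2\Delta\theta=-\dive f(u),
\end{equation}
and so belongs to $C([0,T];H^1)$. Define
\begin{gather*}
m=w+\eps w_t,\qquad \psi=w+2\eps w_t,\\
X=\sigma^2\nabla\theta+f(w)-f(u),\qquad J=\nabla w+\eps^{-1}X,\\
g=\big(w_t^2+|\nabla w|^2+\sigma^2|\nabla w_t|^2+\sigma^2(\Delta w)^2\big)^{1/2},\\
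e=\frac{\eps^2}2\big(w_t^2+\sigma^2|\nabla w_t|^2\big)
+\eps^2\big(|\nabla w|^2+\sigma^2(\Delta w)^2\big)+\frac{\sigma^2}2|\nabla m|^2.
\end{gather*}
Since $u-w=-\sigma^2\Delta w$ and $\sigma\le\eps$, we have
\begin{equation}\label{basic}
|u-w|\le\sigma g,\qquad \tfrac12\eps^2g^2\le e\le2\eps^2g^2.
\end{equation}
To each constant $a\in\RR$ we associate the entropy and the fluxes
\begin{gather*}
E_a=\tfrac12(m-a)^2+e,\qquad q(w,a)=\int_a^w(\xi-a)h'(\xi)\,d\xi,\\
F_a=(\psi-a)J+\sigma^2\Delta w\,\nabla\psi
+\eps^{-1}\big(E_a-\tfrac12(w-a)^2\big)c.
\end{gather*}

\begin{lemma}\label{local}
There is a function $\Dcal\in C([0,T];L^1)$ with $\Dcal\ge\frac\sigma2g^2$ such
that, for every $a\in\RR$,
\begin{equation}\label{ent}
DE_a+\del_xq(w,a)+\Dcal=\eps\dive F_a
\end{equation}
in the sense of distributions. Moreover,
\begin{equation}\label{point}
\begin{gathered}
\eps g+|w-a|+|m-a|\le C\sqrt{E_a},\qquad |F_a|\le C(g+|J|)\sqrt{E_a},\\
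\big|E_a-\tfrac12(w-a)^2\big|\le C\eps g\sqrt{E_a}.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Expanding $\psi\,Lw+\sigma^2\nabla\psi\cdot\nabla Lw$ by the product rule gives
\begin{equation}\label{id1}
\psi\theta+\sigma^2\nabla\psi\cdot\nabla\theta
=\del_tE_0-\eps\dive\big(\psi\nabla w+\sigma^2\Delta w\,\nabla\psi\big)+\eps g^2.
\end{equation}
The computation is first made for mollifications of $w$ in space. It passes to
the limit because it only involves products of $w$, $w_t$, $\theta$, their
gradients, and $\Delta w$, all of which lie in $C([0,T];L^2)$.

On the other hand, \eqref{theta} reads $\theta=\dive X-\dive f(w)$. Thus
$\dive X\in L^2$, and the left-hand side of \eqref{id1} equals
\[
\dive(\psi X)-\psi\dive f(w)+\nabla\psi\cdot\big(f(u)-f(w)\big).
\]
It follows that
\begin{equation}\label{id2}
\del_tE_0+w\dive f(w)+\Dcal=\eps\dive\big(\psi J+\sigma^2\Delta w\,\nabla\psi\big),
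\end{equation}
where
\[
\Dcal=\eps g^2+2\eps w_t\,f'(w)\cdot\nabla w-\nabla\psi\cdot\big(f(u)-f(w)\big).
\]
The subcharacteristic condition $|f'|\le\lambda$ yields
\begin{align*}
\Dcal&\ge\eps g^2-2\lambda\eps|w_t||\nabla w|
-\lambda\sigma^2|\Delta w|\big(|\nabla w|+2\eps|\nabla w_t|\big)\\
&\ge\Big(\eps-\lambda\eps-\frac\sigma2\Big)g^2=\frac\sigma2g^2.
\end{align*}
Next, $\del_tm=\theta+\eps\Delta w$, that is, $\del_tm+\dive f(w)=\eps\dive J$.
We subtract $a$ times this equation from \eqref{id2} and use
\[
(w-a)\dive f(w)=\del_xq(w,a)+c\cdot\nabla_y\tfrac12(w-a)^2.
\]
This proves \eqref{ent}. The bounds \eqref{point} follow from \eqref{basic},
from $m-w=\psi-m=\eps w_t$, and from
$\sigma^2|\Delta w||\nabla\psi|\le3\eps g^2$.
\end{proof}

\begin{corollary}
One has
\begin{equation}\label{diss}
\sup_{t\le T}\int_\Omega(u^2+E_0)\,dz+\eps\int_0^T\!\!\int_\Omega g^2\,dz\,dt\le C.
\end{equation}
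\end{corollary}

\begin{proof}
At $t=0$ we have $w_t=-(1-\sigma^2\Delta)^{-1}\dive v_0$. The operators
$\sigma^j\nabla^j(1-\sigma^2\Delta)^{-1}$, $j=0,1,2$, are uniformly bounded on
$L^2$, so that $\int E_0(0)\,dz\le C\int(u_0^2+|v_0|^2)\,dz$. It remains to
integrate \eqref{ent} with $a=0$ and to use \eqref{basic} and \eqref{point}.
\end{proof}

\subsection{Estimates at an intermediate scale}

We use two averages at the scale $\ell$. The first is the convolution in space
\[
\la\,\cdot\,\ra=\rho*\cdot\,,\qquad
\rho(z)=(2\ell)^{-d}e^{-(|z_1|+\dots+|z_d|)/\ell}.
\]
This kernel satisfies $\eps|\nabla\rho|\le\rho$. It also satisfies the
Poincar\'e inequality for products of exponential measures (see \cite{BL}):
\begin{equation}\label{poinc}
\la w^2\ra-\la w\ra^2\le4\ell^2\la|\nabla w|^2\ra.
\end{equation}
We put
\[
G=\la g^2\ra^{1/2},\qquad \Gamma(t,y)=\|G(t,\cdot,y)\|_{L^2(-R,R)},
\]
so that \eqref{diss} gives
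\begin{equation}\label{Gamma}
\int_0^T\!\!\int\Gamma^2\,dy\,dt\le\frac C\eps.
\end{equation}

The second average preserves compact supports. Fix a smooth, even function
$\chi\ge0$ with integral $1$ and support in the unit ball, and write
$\chi_\ell=\ell^{-d}\chi(\cdot/\ell)$. Define
\[
\ub=\chi_\ell*u,\qquad p=\ub+\eps(\ub_t-c\cdot\nabla_y\ub),\qquad
\Ub=\int_{-R}^x\ub\,dx',\qquad V=\int_{-R}^xp\,dx'.
\]
These functions are $C^1$ in $t$ and smooth in $z\in\overline\Omega$, and
$\ub$, $p$ vanish for $R-2\le|x|\le R$. Since
$D(\del_t-c\cdot\nabla_y)=\del_t^2-(c\cdot\nabla_y)^2$, mollifying \eqref{wave}
and integrating in $x$ gives
\begin{equation}\label{pot}
DV+\chi_\ell*h(u)=\eps\,\del_x^2\Ub+\eps\dive_y(B\nabla_y\Ub).
\end{equation}
Below, a notation such as $\la E_a\ra|_{a=k}$ means that the average is taken
with $a$ constant, and that $a=k(t,z)$ is substituted afterwards.

\begin{lemma}\label{scale}
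The following inequalities hold pointwise:
\begin{gather}
\la|J|^2\ra\le CG^2,\label{s1}\\
|p-\ub|+\ell|\nabla(p-\ub)|\le C\eps G,\label{s2}\\
\la(w-a)^2\ra\big|_{a=p}\le C\ell^2G^2,\label{s3}\\
\big|DV+h(p)-\eps\dive_y(B\nabla_y\Ub)\big|\le C\ell G.\label{s4}
\end{gather}
\end{lemma}

\begin{proof}
Write the right-hand side of \eqref{theta} as $-\dive f(w)-\dive(f(u)-f(w))$,
and test the equation on $\RR^d$ with $\rho(z-\cdot)\theta$. As
$\sigma|\nabla\rho|\le\rho$, $|\dive f(w)|\le g$ and $|f(u)-f(w)|\le\sigma g$, we
obtain
\[
\la\theta^2+\sigma^2|\nabla\theta|^2\ra
\le\big\la\sigma|\theta||\nabla\theta|+2g|\theta|+\sigma g|\nabla\theta|\big\ra.
\]
Hence $\sigma^2\la|\nabla\theta|^2\ra\le CG^2$, which implies \eqref{s1}.

We have $\ub=(\chi_\ell-\sigma^2\Delta\chi_\ell)*w$ and
$|\nabla^j\chi_\ell|\le C\ell^{-j}\rho$ for $0\le j\le3$. Therefore
\[
|\ub_t|+|\nabla\ub|+\ell|\nabla\ub_t|+\ell|\nabla^2\ub|\le CG,
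\]
and \eqref{s2} follows. By \eqref{basic} and \eqref{poinc}, we also have
$|\ub-\la w\ra|\le C\ell G$. Thus $|p-\la w\ra|\le C\ell G$, and \eqref{poinc}
gives \eqref{s3}. Finally, \eqref{basic} and \eqref{s3} show that
$|\chi_\ell*h(u)-h(p)|\le C\ell G$. Since $\del_x^2\Ub=\del_x\ub$, we deduce
\eqref{s4} from \eqref{pot}.
\end{proof}

We will compare $V$ with functions of the following type.

\begin{definition}
A \textbf{regular subsolution} is a function $\varphi=\int_{-R}^xk\,dx'$, where
$k\in C^1([0,T]\times\TT^d)$ vanishes for $R-1\le|x|\le R$, such that
\[
|k|\le\|u_0\|_{L^\infty},\qquad D\varphi+h(k)\le0.
\]
We then write $M=1+\sup(|k_t|+|\nabla k|)$.
\end{definition}

Given a regular subsolution and a number $\mu\in(0,1]$, set
\[
N=\mu+\la E_a\ra\big|_{a=k},\qquad
Q=\big\la q(w,a)-\eps F_a\cdot e_1\big\ra\big|_{a=k},
\]
and let $F$ be the vector of the $y$-components of $\la F_a\ra|_{a=k}$. The
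periodization of $\rho$ is Lipschitz continuous, so these functions are $C^1$ in
$z$. By \eqref{ent}, $N$ is $C^1$ in $(t,z)$. From now on, the constants $C$ are
independent of $k$ and $\mu$.

\begin{lemma}\label{rel}
The averaged entropy $N$ satisfies
\begin{equation}\label{relent}
DN+\del_xQ+\frac\sigma2G^2\le\eps\dive_yF+CM\sqrt N.
\end{equation}
Furthermore,
\begin{gather}
|p-k|\le C\sqrt N,\qquad |F|+|\nabla N|\le C(G+M)\sqrt N,\label{r1}\\
\big|N-\mu-\tfrac12(p-k)^2\big|+|Q-q(p,k)|\le C\ell G\sqrt N,\label{r2}\\
|Q|\le C\ell^2G^2\qquad\text{for }R-1\le|x|\le R.\label{r3}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{point}, \eqref{s1} and the Cauchy--Schwarz inequality, at $a=k$ we
have
\begin{equation}\label{aux}
\begin{gathered}
\eps G+\la(w-a)^2\ra^{1/2}+\la|m-a|\ra\le C\sqrt N,\\
\la|F_a|\ra+\eps^{-1}\big\la|E_a-\tfrac12(w-a)^2|\big\ra\le CG\sqrt N.
\end{gathered}
\end{equation}
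We average \eqref{ent} and substitute $a=k$. The chain rule produces derivatives
of $k$ multiplied by the averages of
\[
\del_aE_a=a-m,\qquad \del_aq(w,a)=h(a)-h(w),\qquad
\eps\,\del_aF_a=-\eps(J+w_tc).
\]
These averages are bounded by $C\sqrt N$, which proves \eqref{relent}.

The bounds on $p-k$ and $F$ follow from \eqref{basic}, \eqref{s2} and
\eqref{aux}. The bound on $\nabla N$ follows from \eqref{aux}, from
$\eps|\nabla\rho|\le\rho$, and from the identity
\[
\nabla N=\Big(\la(w-a)\nabla w\ra+\nabla\rho*\big(E_a-\tfrac12(w-a)^2\big)
+\la a-m\ra\nabla k\Big)\Big|_{a=k}.
\]
Both $\frac12|(w-a)^2-(p-a)^2|$ and $|q(w,a)-q(p,a)|$ are at most
$|w-p|(|w-a|+|p-a|)$. Averaging with $p$ frozen, and using \eqref{s3},
\eqref{r1} and \eqref{aux}, we get \eqref{r2}. Lastly, for $R-1\le|x|\le R$ we
have $p=k=0$. There, \eqref{s3} and \eqref{basic} give
$\la w^2+E_0\ra\le C\ell^2G^2$, and \eqref{r3} follows from \eqref{point} and
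\eqref{s1}.
\end{proof}

\subsection{A global minimum principle}

The central estimate of the paper states that $V$ cannot fall appreciably below a
regular subsolution.

\begin{proposition}\label{minp}
There is $\beta\in(0,1/12)$, depending only on $d$ and $\lambda$, such that for
small $\eps$, every regular subsolution $\varphi$ and every $t\le T$,
\[
\int\max_{|x|\le R}(\varphi-V)(t,x,y)\,dy
\le\int\max_{|x|\le R}(\varphi-V)(0,x,y)\,dy+CM^2\eps^\beta.
\]
\end{proposition}

We first construct the functional used in the proof. By \eqref{Gamma}, there is
$r\in(R-1,R)$ such that
\begin{equation}\label{ends}
\int_0^T\!\!\int\big(G^2(t,r,y)+G^2(t,-r,y)\big)\,dy\,dt\le\frac C\eps.
\end{equation}
Let $I=[-r,r]$ and $W=V-\varphi$. Then $\del_xW=p-k$, and $W$ has the same
minimum over $I$ as over $[-R,R]$. Let $\alpha\in(0,1]$ be a number that will be
fixed in terms of $d$ and $\lambda$, and suppose that $\mu\le\alpha$. For each
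$(t,y)$, define
\begin{equation}\label{Phi}
\Phi(t,y)=\min_{s<\min_IW}\Big(-s+\mu^2\int_I\frac{N}{(W-s)^\alpha}\,dx\Big).
\end{equation}
The expression in parentheses has a positive second derivative in $s$. Its first
derivative tends to $-1$ as $s\to-\infty$. It tends to $+\infty$ as
$s\to\min_IW$, because $N\ge\mu$ and $W$ is Lipschitz continuous in $x$. Hence
there is a unique minimizer $s=s(t,y)$, which is $C^1$ by the implicit function
theorem. We set
\[
P=W-s,\qquad Z=\mu^2P^{-\alpha},\qquad \omega=\frac{\alpha ZN}{P}.
\]
The minimality of $s$ and the definition of $Z$ give
\begin{equation}\label{norm}
\int_I\omega\,dx=1,\qquad \del_xZ=-\frac\omega N\,(p-k).
\end{equation}
The letter $K$ will denote quantities of the form $C\mu^{-n}$, where $n\ge1$
depends only on $\alpha$, and $C$ may depend on $\alpha$.

\begin{lemma}\label{weight}
For every $(t,y)$ one has
\begin{gather}
0\le\Phi+\min_IW\le\mu\Big(1+\int_IN\,dx\Big),\label{w0}\\
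\int_IZN\,dx\le\mu\Big(\frac1\alpha+\int_IN\,dx\Big),\label{w1}\\
\max_I\Big(Z+\frac1P\Big)\le K,\qquad
\int_I\omega G\,dx\le K(M+\Gamma)^{3/2}.\label{w2}
\end{gather}
\end{lemma}

\begin{proof}
The lower bound in \eqref{w0} is clear, and the upper bound is obtained by
trying $s=\min_IW-\mu$ in \eqref{Phi}. Where $P\ge\mu$ we have $Z\le\mu$, and
where $P\le\mu$ we have $ZN=P\omega/\alpha\le\mu\omega/\alpha$. This proves
\eqref{w1}.

If $Z\ge1$ held on all of $I$, then $P\le\mu^2$ and $\omega\ge\alpha/\mu\ge1$ on
$I$. This contradicts \eqref{norm}, since $|I|>1$. So $\min_IZ<1$. By
\eqref{norm} and \eqref{r1}, we also have $|\del_xZ|\le C\mu^{-1/2}\omega$. Thus
$Z\le C\mu^{-1/2}$ on $I$, and $1/P=(Z/\mu^2)^{1/\alpha}\le K$.

In particular,
\[
\frac\omega N=\frac{\alpha Z}P\le K,\qquad
\frac N{P^2}=\frac{\omega P^{\alpha-1}}{\alpha\mu^2}\le K\omega.
\]
Together with \eqref{r1}, these bounds give
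\[
|\del_x\omega|\le\omega\frac{|\del_xN|}N+2\omega\frac{|p-k|}P
\le K\big(\omega^{1/2}(G+M)+\omega^{3/2}\big).
\]
Integrating over $I$ and using \eqref{norm}, we find
\[
\max_I\omega\le1+K(M+\Gamma)+K\big(\max_I\omega\big)^{1/2},
\]
whence $\max_I\omega\le K(M+\Gamma)$. Since
$\int_I\omega G\,dx\le(\max_I\omega)^{1/2}\,\Gamma$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{minp}]
As $s$ is a critical point in \eqref{Phi}, we have
\[
D\Phi=\int_I(Z\,DN-\omega\,DW)\,dx.
\]
By \eqref{s4} and the subsolution property,
\[
DW\ge h(k)-h(p)+\eps\dive_y(B\nabla_y\Ub)-C\ell G.
\]
Combining this with \eqref{relent} and integrating in $y$, we obtain
\[
\frac d{dt}\int\Phi\,dy\le S_1+S_2+S_3,
\]
where, with all double integrals taken over $I\times\TT^{d-1}$,
\begin{align*}
S_1&=\iint\Big(-Z\,\del_xQ+\omega\big(h(p)-h(k)\big)+C\ell\omega G\Big),\\
S_2&=\eps\iint\Big(Z\dive_yF-\omega\dive_y(B\nabla_y\Ub)
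-\frac{1-\lambda}2ZG^2\Big),\\
S_3&=CM\iint Z\sqrt N.
\end{align*}

\emph{The longitudinal term.} We integrate by parts in $x$. By \eqref{r3},
\eqref{ends} and \eqref{w2}, the time integral of the boundary terms is at most
$K\ell^2/\eps$. By \eqref{norm}, the remaining integrand is
\begin{equation}\label{long}
\frac\omega N\Big(N\big(h(p)-h(k)\big)-(p-k)Q\Big)+C\ell\omega G.
\end{equation}
Here we use the convexity of $h$. With $\xi_0=(p+k)/2$, it gives
\begin{equation}\label{sign}
\begin{aligned}
&(p-k)\,q(p,k)-\tfrac12(p-k)^2\big(h(p)-h(k)\big)\\
&\qquad=(p-k)\int_k^p(\xi-\xi_0)\big(h'(\xi)-h'(\xi_0)\big)\,d\xi\ge0.
\end{aligned}
\end{equation}
In view of \eqref{r2}, \eqref{sign}, \eqref{r1} and $N\ge\mu$, the expression in
large parentheses in \eqref{long} is at most
\[
\big(\mu+C\ell G\sqrt N\big)|p-k|\le C\big(\sqrt\mu+\ell G\big)N.
\]
So \eqref{long} is at most $C\omega(\sqrt\mu+\ell G)$. From \eqref{norm},
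\eqref{w2}, \eqref{Gamma} and H\"older's inequality, we conclude that
\begin{equation}\label{S1}
\int_0^tS_1\,dt'\le C\sqrt\mu+KM^2\ell\eps^{-3/4}+K\ell^2/\eps.
\end{equation}

\emph{The transverse term.} Write $\nabla_y\Ub=\nabla_yP+\nabla_ys+Y$, where
\[
Y=\nabla_y(\Ub-V+\varphi),\qquad |Y|\le C\Big(M+\frac\eps\ell\,\Gamma\Big)
\]
by \eqref{s2}. We integrate by parts in $y$. The term containing $\nabla_ys$
vanishes, because $s$ does not depend on $x$ and $\int_I\nabla_y\omega\,dx=0$ by
\eqref{norm}. With $\zeta=\nabla_yP/P$, we have
\[
\nabla_yZ=-\alpha Z\zeta,\qquad
\nabla_y\omega=\frac{\alpha Z}P\big(\nabla_yN-(1+\alpha)N\zeta\big).
\]
Consequently $S_2=\eps\iint Z\big(\alpha\Theta-\frac{1-\lambda}2G^2\big)$, where
\[
\Theta=\zeta\cdot F+\big(\nabla_yN-(1+\alpha)N\zeta\big)\cdot
B\Big(\zeta+\frac YP\Big).
\]
By \eqref{r1}, the positivity of $B$, and Young's inequality,
\begin{align*}
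\Theta&\le-(1-\lambda^2)N|\zeta|^2
+C\sqrt N|\zeta|\Big(G+M+\frac{\sqrt N|Y|}P\Big)+C(G+M)\frac{\sqrt N|Y|}P\\
&\le C_*\Big(G^2+M^2+\frac{N|Y|^2}{P^2}\Big).
\end{align*}
The constant $C_*\ge1$ depends only on $d$ and $\lambda$, and not on $\alpha$.
We now fix
\[
\alpha=\frac{1-\lambda}{2C_*}.
\]
The terms in $G^2$ then cancel. Since $\alpha ZN/P^2=\omega/P\le K\omega$, we
are left with
\[
S_2\le K\eps\int\Big(M^2+\frac{\eps^2}{\ell^2}\,\Gamma^2\Big)dy,
\]
and \eqref{Gamma} gives
\begin{equation}\label{S2}
\int_0^tS_2\,dt'\le K\big(M^2\eps+\eps^2/\ell^2\big).
\end{equation}

\emph{Conclusion.} Since $N\le1+2\la E_0\ra+k^2$, \eqref{diss} shows that
$\iint N\le C$. Hence, by \eqref{w1},
\[
S_3\le CM\mu^{-1/2}\iint ZN\le CM\sqrt\mu.
\]
We add this to \eqref{S1} and \eqref{S2}, and recall that $\ell=\eps^{11/12}$.
For some $n\ge1$ depending only on $d$ and $\lambda$, we obtain
\[
\int\Phi(t,y)\,dy\le\int\Phi(0,y)\,dy+CM^2\big(\sqrt\mu+\mu^{-n}\eps^{1/6}\big).
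\]
Take $\beta=1/(12n+6)$ and $\mu=\eps^{2\beta}$, so that $\mu\le\alpha$ for small
$\eps$. The last term is then at most $CM^2\eps^\beta$. By \eqref{w0},
$\int\Phi\,dy$ differs from $\int\max_x(\varphi-V)\,dy$ by at most $C\mu$.
Proposition~\ref{minp} is proved.
\end{proof}

\section{Proof of convergence}\label{PC}

Proposition \ref{minp} bounds $V$ from below by the primitive of the entropy
solution, and the opposite bound will come from Jensen's inequality. In this
section $u$, $\ub$, $p$ and $u^*$ are extended by zero from $\Omega$ to
$\RR\times\TT^{d-1}$, and their primitives are extended accordingly. Set
$U^*=\int_{-R}^xu^*\,dx'$, so that
\begin{equation}\label{HJ}
DU^*+h(u^*)=0.
\end{equation}
For almost every $y$, the function $(t,x)\mapsto u^*(t,x,y+ct)$ is the
one-dimensional entropy solution with flux $h$ and data $u_0(\cdot,y)$. Indeed,
the function assembled from these one-dimensional solutions satisfies Kruzhkov's
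inequalities for \eqref{CL}, and the entropy solution is unique. By
Theorem~\ref{known},
\begin{equation}\label{HL}
U^*(t,x,y+ct)=\inf_\xi\big(U^*(0,x-\xi t,y)+t\,h^*(\xi)\big).
\end{equation}
We denote by $\nu(\kappa)=\sup_{|z|\le\kappa}\|u_0(\cdot+z)-u_0\|_{L^1}$ the
modulus of continuity of the data.

\begin{lemma}\label{prim}
For small $\eps$ and every $\kappa\in[\ell,1]$,
\[
\sup_{t\le T}\|V(t)-U^*(t)\|_{L^1(\Omega)}\le C\eta,\qquad
\eta:=\nu(\kappa)+\kappa^{-2}\eps^\beta.
\]
\end{lemma}

\begin{proof}
Let $\|\Psi\|_*=\int\sup_x|\Psi|\,dy$. This norm is invariant under
translations, and $\|\Psi\|_*\le\|\del_x\Psi\|_{L^1}$ if $\Psi$ vanishes for
$x\le-R$. The function $\ub_t$ solves
\[
\eps\,\del_t\ub_t+\ub_t=\eps\Delta\ub-\dive\big(\chi_\ell*f(u)\big),\qquad
\ub_t(0)=-\dive(\chi_\ell*v_0).
\]
By \eqref{diss}, the right-hand side and the initial value are bounded by
$C/\ell$ in $L^2$. The same is therefore true of $\ub_t(t)$, and it is also true
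of $\nabla\ub(t)$. Thus
\begin{equation}\label{pu}
\sup_{t\le T}\|p(t)-\ub(t)\|_{L^2}\le C\eps/\ell\le C\eps^\beta.
\end{equation}
In particular, $\|V(0)-U^*(0)\|_*\le C\eta$.

By \eqref{HJ} and Jensen's inequality, $\varphi=\chi_\kappa*U^*$ is a regular
subsolution, with $k=\chi_\kappa*u^*$ and $M\le C/\kappa$. The $L^1$ contraction
property gives $\|\varphi(t)-U^*(t)\|_*\le\nu(\kappa)$. Since $U^*-V$ vanishes
at $x=-R$, Proposition \ref{minp} yields
\begin{equation}\label{lower}
\|(U^*-V)^+(t)\|_*\le C\eta.
\end{equation}

Next, let $V_\kappa=\chi_\kappa*V$. From \eqref{pot} and Jensen's inequality, we
get $DV_\kappa+h(\del_xV_\kappa)\le S$, where
\[
S=\eps\big|(\del_x^2+\dive_yB\nabla_y)\chi_\kappa*\Ub\big|
+\big|\del_x\chi_\kappa*(V-\Ub)\big|.
\]
By \eqref{diss} and \eqref{pu},
$\|S(t)\|_*\le C\kappa^{-2}\eps+C\kappa^{-1}\eps^\beta\le C\eta$. For every
$\xi$ we have $DV_\kappa+\xi\,\del_xV_\kappa\le h^*(\xi)+S$. Integration along
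straight lines gives
\[
V_\kappa(t,x,y+ct)\le V_\kappa(0,x-\xi t,y)+t\,h^*(\xi)
+\int_0^t\sup_{x'}S(t',x',y+ct')\,dt'.
\]
We minimize over $\xi$, compare with \eqref{HL}, and use
$\|V_\kappa(0)-U^*(0)\|_*\le C\eta$. The result is
\begin{equation}\label{upper}
\|(V_\kappa-U^*)^+(t)\|_*\le C\eta.
\end{equation}
Finally, $\int_\Omega V\,dz=\int(R-x)p\,dz$. This integral does not change when
$p$ is replaced by $\chi_\kappa*p$, because $\chi$ is even. Hence
$\int_\Omega V\,dz=\int_\Omega V_\kappa\,dz$, and
\[
\int_\Omega|V-U^*|\,dz=\int_\Omega(V_\kappa-U^*)\,dz+2\int_\Omega(U^*-V)^+\,dz
\le C\eta
\]
by \eqref{lower} and \eqref{upper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Letting $\eps\to0$ and then $\kappa\to0$ in Lemma \ref{prim}, we see that
$V\to U^*$ in $L^1(\Omega)$, uniformly in $t\le T$. Thus $p(t)\to u^*(t)$ in the
sense of distributions. By \eqref{pu} and \eqref{diss}, $u(t)\to u^*(t)$ weakly
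in $L^2$ for each $t$. Now consider
\[
H=h(u)-h(u^*)-h'(u^*)(u-u^*)\ge0.
\]
Integrating \eqref{pot} and \eqref{HJ} over $(0,T)\times\Omega$, we find
\begin{equation}\label{H}
\int_0^T\!\!\int_\Omega H\,dz\,dt=-\Big[\int_\Omega(V-U^*)\,dz\Big]_0^T
-\int_0^T\!\!\int_\Omega h'(u^*)(u-u^*)\,dz\,dt.
\end{equation}
The right-hand side tends to zero. Hence $H\to0$ in $L^1$, and $f(u)\to f(u^*)$
weakly. Since
\[
v(t)=e^{-t/\eps}v_0+\frac1\eps\int_0^te^{-(t-t')/\eps}
\big(f(u)-\eps\nabla u\big)(t')\,dt',
\]
we get $v\to f(u^*)$ in the sense of distributions. This proves (1).

On $(0,T)\times\Bcal$, the function $u^*$ takes its values in $\Ical$. Under the
assumption of (2), for each $\delta>0$ there is therefore a constant $C_\delta$
such that $|u-u^*|\le\delta+C_\delta H$ on this set. This proves (2).

Under the assumptions of (3), we have $\nu(\kappa)\le C\kappa$. We choose
$\kappa=\eps^{\beta/3}$, so that $\eta\le C\kappa$. By conservation of mass,
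$h'(u^*)$ may be replaced in \eqref{H} by $\Lambda=h'(u^*)-h'(0)$. This function
is compactly supported, and bounded in $L^\infty\cap BV$ uniformly in time.
Hence, for $\delta\le1$, the mollification $\Lambda_\delta=\chi_\delta*\Lambda$
satisfies $\|\Lambda-\Lambda_\delta\|_{L^2}\le C\sqrt\delta$ and
$|\nabla\Lambda_\delta|\le C/\delta$. At each time, we write
\begin{align*}
\int_\Omega\Lambda(u-u^*)\,dz
={}&\int_\Omega(\Lambda-\Lambda_\delta)(u-u^*)\,dz
+\int_\Omega(\Lambda_\delta-\chi_\ell*\Lambda_\delta)\,u\,dz\\
&+\int_\Omega\Lambda_\delta(\ub-p)\,dz
-\int_\Omega\del_x\Lambda_\delta\,(V-U^*)\,dz.
\end{align*}
By \eqref{diss}, \eqref{pu} and Lemma \ref{prim}, this is bounded in absolute
value by $C(\sqrt\delta+\kappa/\delta)$. With $\delta=\kappa^{2/3}$, \eqref{H}
gives $\|H\|_{L^1}\le C\kappa^{1/3}$. Uniform convexity implies
$|u-u^*|\le C(H+\sqrt H)$ on $(0,T)\times\Bcal$. Therefore
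\[
\|u-u^*\|_{L^1((0,T)\times\Bcal)}\le C\kappa^{1/6},
\]
which is (3) with $\gamma=\beta/18$.
\end{proof}

\section{Examples and remarks}\label{EX}

\subsection{The two-dimensional Burgers equation}

Take $d=2$ and $A=\mathrm{diag}(a_1,a_2)$, the diagonal form used in \cite{JX}.
Let $f=(h,h)$, where $h(u)=u^2/2$ for $|u|\le u_{\max}$ and $h$ is continued
affinely as a $C^1$ function. For $\|u_0\|_{L^\infty}<u_{\max}$, the function
$u^*$ is the entropy solution of
\[
\del_tu+\del_{z_1}(u^2/2)+\del_{z_2}(u^2/2)=0.
\]
Theorem \ref{main} gives strong convergence, with an algebraic rate for data of
bounded variation, as soon as
\[
u_{\max}^2\Big(\frac1{a_1}+\frac1{a_2}\Big)<1.
\]
Concave fluxes, such as those of traffic flow, are included by changing the
signs of $h$ and $b$ in \eqref{conv}.

\subsection{On the assumptions}

The threshold $\lambda=1$ in \eqref{sub} cannot be raised. Let $A=\mathrm{Id}$
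and $f(u)=uc$ with $|c|>1$. Then \eqref{JX} has solutions proportional to
$\exp((\tau t+i\xi\cdot z)/\eps)$ whenever
\[
\tau^2+\tau+|\xi|^2+i\,c\cdot\xi=0,
\]
and this equation has a root with positive real part if $|c\cdot\xi|>|\xi|$.
This is the classical instability behind the subcharacteristic condition. By the
uniform boundedness principle, for each $t>0$ there are bounded data for which
$u^\eps(t)$ is unbounded in $L^2_{\rm loc}$ as $\eps\to0$. Conclusion (1) of
Theorem \ref{main} then fails. We do not treat the borderline case $\lambda=1$.

The convexity of $h$ enters Section \ref{EE} only through \eqref{sign}, but it
is essential to the method. When the flux has an inflection point, one entropy
inequality admits nonclassical shocks (see LeFloch \cite{LeF}). Whether
\eqref{sub} alone excludes such shocks in the limit of \eqref{JX}, for $d\ge2$,
remains open.

\begin{thebibliography}{99}

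\bibitem{BE} \textsc{M. Bardi and L.C. Evans},
On Hopf's formulas for solutions of Hamilton--Jacobi equations,
Nonlinear Anal. 8 (1984), 1373--1381.

\bibitem{Bi} \textsc{S. Bianchini},
Hyperbolic limit of the Jin--Xin relaxation model,
Comm. Pure Appl. Math. 59 (2006), 688--753.

\bibitem{BL} \textsc{S. Bobkov and M. Ledoux},
Poincar\'e's inequalities and Talagrand's concentration phenomenon for the
exponential distribution, Probab. Theory Related Fields 107 (1997), 383--400.

\bibitem{Br} \textsc{P. Brenner},
The Cauchy problem for symmetric hyperbolic systems in $L_p$,
Math. Scand. 19 (1966), 27--37.

\bibitem{CC} \textsc{G. Cao and G.-Q. Chen},
Minimal entropy conditions for scalar conservation laws with general convex
fluxes, arXiv:2212.11430.

\bibitem{CLL} \textsc{G.-Q. Chen, C.D. Levermore, and T.-P. Liu},
Hyperbolic conservation laws with stiff relaxation terms and entropy,
Comm. Pure Appl. Math. 47 (1994), 787--830.

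\bibitem{CCL} \textsc{B. Cockburn, F. Coquel, and P.G. LeFloch},
Convergence of the finite volume method for multidimensional conservation laws,
SIAM J. Numer. Anal. 32 (1995), 687--705.

\bibitem{CS} \textsc{T. Crin-Barat and L.-Y. Shou},
Diffusive relaxation limit of the multi-dimensional hyperbolic Jin--Xin system,
arXiv:2211.10663.

\bibitem{DOW} \textsc{C. De Lellis, F. Otto, and M. Westdickenberg},
Minimal entropy conditions for Burgers equation,
Quart. Appl. Math. 62 (2004), 687--700.

\bibitem{GT} \textsc{L. Gosse and A.E. Tzavaras},
Convergence of relaxation schemes to the equations of elastodynamics,
Math. Comp. 70 (2001), 555--577.

\bibitem{JX} \textsc{S. Jin and Z. Xin},
The relaxation schemes for systems of conservation laws in arbitrary space
dimensions, Comm. Pure Appl. Math. 48 (1995), 235--276.

\bibitem{KR} \textsc{K.H. Karlsen and N.H. Risebro},
A note on front tracking and the equivalence between viscosity solutions of
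Hamilton--Jacobi equations and entropy solutions of scalar conservation laws,
Nonlinear Anal. 50 (2002), 455--469.

\bibitem{KT} \textsc{M.A. Katsoulakis and A.E. Tzavaras},
Contractive relaxation systems and the scalar multidimensional conservation law,
Comm. Partial Differential Equations 22 (1997), 195--233.

\bibitem{KV} \textsc{S.G. Krupa and A.F. Vasseur},
On uniqueness of solutions to conservation laws verifying a single entropy
condition, arXiv:1709.05610.

\bibitem{Kr} \textsc{S.N. Kruzhkov},
First order quasilinear equations in several independent variables,
Math. USSR Sb. 10 (1970), 217--243.

\bibitem{Lax} \textsc{P.D. Lax},
Hyperbolic systems of conservation laws II,
Comm. Pure Appl. Math. 10 (1957), 537--566.

\bibitem{LeF} \textsc{P.G. LeFloch},
\emph{Hyperbolic systems of conservation laws. The theory of classical and
nonclassical shock waves}, Birkh\"auser, Basel, 2002.

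\bibitem{Liu} \textsc{T.-P. Liu},
Hyperbolic conservation laws with relaxation,
Comm. Math. Phys. 108 (1987), 153--175.

\bibitem{LX} \textsc{T. Luo and Z. Xin},
Nonlinear stability of shock fronts for a relaxation system in several space
dimensions, J. Differential Equations 139 (1997), 365--408.

\bibitem{N1} \textsc{R. Natalini},
Convergence to equilibrium for the relaxation approximations of conservation
laws, Comm. Pure Appl. Math. 49 (1996), 795--823.

\bibitem{N2} \textsc{R. Natalini},
A discrete kinetic approximation of entropy solutions to multidimensional scalar
conservation laws, J. Differential Equations 148 (1998), 292--317.

\bibitem{Pa} \textsc{E.Yu. Panov},
Uniqueness of the solution of the Cauchy problem for a first order quasilinear
equation with one admissible strictly convex entropy,
Math. Notes 55 (1994), 517--525.

\bibitem{Se} \textsc{D. Serre},
Relaxations semi-lin\'eaire et cin\'etique des syst\`emes de lois de
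conservation, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 17 (2000), 169--192.

\bibitem{SZ} \textsc{M. Sroczinski and K. Zumbrun},
Non-linear stability of shock profiles in dissipative hyperbolic-hyperbolic
systems, arXiv:2510.09287.

\bibitem{Tz} \textsc{A.E. Tzavaras},
Materials with internal variables and relaxation to conservation laws,
Arch. Ration. Mech. Anal. 146 (1999), 129--155.

\bibitem{Yong} \textsc{W.-A. Yong},
Singular perturbations of first-order hyperbolic systems with stiff source
terms, J. Differential Equations 155 (1999), 89--132.

\end{thebibliography}

\end{document}
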